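\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\begin{document}

\title{Shifted primes with exactly two prime factors in $\mathbb{F}_q[T]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathbb{F}_q$ be any finite field of characteristic at least $5$. We show that for every non-zero $h\in\mathbb{F}_q[T]$ there are infinitely many primes $P$ for which $P+h$ is a product of exactly two primes, and that every monic polynomial of large degree is the sum of a prime and such a product. The same holds with any larger number of factors in place of two. This follows from the Hardy--Littlewood formula for prime pairs $P$, $dP+h$, which we prove for each $h$ and almost all multipliers $d$ of degree a suitable multiple of $\log\deg P$. The results apply in particular to prime fields.
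\end{abstract}

\maketitle

\section{Introduction}

Our subject is the parity problem for shifted primes in a polynomial ring over a fixed finite field.

Let $q$ be a power of a prime $p\ge5$, let $R=\mathbb{F}_q[T]$ and let $K$ be its fraction field. A \emph{prime} is a monic irreducible polynomial, and $\varpi$ always denotes a prime. We write $\M_j$ for the set of monic polynomials of degree $j$, and $R_j$ for the group of polynomials of degree less than $j$. We put $|f|=q^{\deg f}$. The M\"obius, von Mangoldt and divisor functions are $\mu$, $\Lambda$ and $\tau$, and $\E$ denotes an average.

Chen \cite{Chen} proved that for infinitely many rational primes $P$, the number $P+2$ has at most two prime factors. Car \cite{Car} carried his method over to $R$. Sieve methods cannot tell an odd number of prime factors from an even number. So they leave open whether, for a given $h\neq 0$ and a given $k$, the equation
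\begin{equation}\label{eq:problem}
P+h=P_1\cdots P_k
\end{equation}
has infinitely many solutions in primes. In \S\ref{s:last} we answer this over $R$ for every $k\ge2$.

\begin{theorem}\label{thm:chen}
Suppose $k\ge2$ and that $n$ is sufficiently large in terms of $q$ and $k$.
\begin{enumerate}
\item[i.] For every non-zero $h\in R_n$ there is a prime $P$ of degree $n$ such that $P+h$ is a product of exactly $k$ distinct primes.
\item[ii.] Every element of $\M_n$ is the sum of a prime of degree $n$ and a product of exactly $k$ distinct primes.
\end{enumerate}
In both cases $k-1$ of the $k$ factors can be taken to have degree $\lceil 6\log_q n\rceil$.
\end{theorem}

The closest earlier work is that of W. Sawin and M. Shusterman \cite{SS}. They proved the twin prime conjecture in $R$, with its asymptotic formula, when $p$ is odd and $q>685090\,p^2$. This condition excludes every prime field. For constant shifts $h$, Hall \cite{Hall} and Pollack \cite{Pollack} constructed twin primes over small fields by a substitution method. The limit $q\to\infty$ with $n$ fixed is treated in \cite{BS}. Over $\mathbb{Z}$, the preprint \cite{OpenAI} shows that $\mu(P-1)=1$ for infinitely many primes $P$, a statement which does not bound the number of factors.

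We will deduce Theorem \ref{thm:chen} from an asymptotic formula. To state it we need the following notion.

\begin{definition}\label{def:form}
Fix $A>0$, and let $s$ be an integer with $n-A\log n\le s\le n$. A \emph{form} is a polynomial $L(X)=dX+h$, with $d,h\in R$ non-zero and coprime, which maps $\M_s$ into $\M_n$.
\end{definition}

A form has $\deg d\le n-s$ and $\deg h\le n$, and distinct forms are not proportional. For distinct forms $L_1,\dots,L_k$, let $\omega(\varpi)$ be the number of roots of $XL_1(X)\cdots L_k(X)$ modulo $\varpi$, and put
$$\mathfrak{S}(L_1,\dots,L_k)=\prod_\varpi\Bigl(1-\frac{\omega(\varpi)}{|\varpi|}\Bigr)\Bigl(1-\frac1{|\varpi|}\Bigr)^{-k-1}.$$
Throughout the paper $n$ tends to infinity, and implied constants may depend on $q$, $k$ and $A$.

\begin{theorem}\label{thm:tuples}
Suppose $k\ge1$ and that $\mathcal{F}_1,\dots,\mathcal{F}_k$ are sets of forms, each with at least $n^{k+4}$ elements. For all but a proportion $O(1/n)$ of the tuples $(L_1,\dots,L_k)\in\mathcal{F}_1\times\dots\times\mathcal{F}_k$,
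$$\E_{c\in\M_s}\Lambda(c)\Lambda(L_1(c))\cdots\Lambda(L_k(c))=\mathfrak{S}(L_1,\dots,L_k)+O(n^{-1/3}).$$
\end{theorem}

No additive structure is required of the sets $\mathcal{F}_i$. So one may keep the shift $h$ fixed and vary only the multiplier $d$. This is what Theorem \ref{thm:chen} needs.

We now fix the following parameters:
$$\kappa=10^{-4},\qquad w=\lfloor n/(\log n)^4\rfloor,\qquad W=\lfloor n/(\log n)^6\rfloor .$$

\begin{definition}\label{def:rough}
Let $\Pi$ be the product of the primes of degree at most $w$. A polynomial is \emph{rough} if it is coprime to $\Pi$. Let $\rho$ be the indicator function of the rough polynomials, and put
$$\Lambda^\sharp=\rho\cdot\prod_{\varpi|\Pi}(1-|\varpi|^{-1})^{-1}.$$
A \emph{sifting function} is the indicator function of a set obtained from $R$ by removing, for each $\varpi|\Pi$, some number $k_\varpi=O(1)$ of residue classes modulo $\varpi$. Its \emph{density} is $\prod_{\varpi|\Pi}(1-k_\varpi/|\varpi|)$. A quantity is \emph{negligible} if it is $O_B(n^{-B})$ for every $B$.
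\end{definition}

Theorem \ref{thm:tuples} comes from a bilinear estimate.

\begin{theorem}\label{thm:bilinear}
Suppose $k\ge0$ and that $L_1,\dots,L_k$ are distinct forms. Put $S(c)=\rho(c)\prod_i\rho(L_i(c))$, and let $\beta:\M_s\to\mathbb{R}$ satisfy $|\beta|\le n^{k+1}S$. For large $n$, all but at most $n^{k+4}$ forms $L$ satisfy
$$\Bigl|\E_{c\in\M_s}\beta(c)\,(\Lambda-\Lambda^\sharp)(L(c))\Bigr|\le n^{-1/3}.$$
\end{theorem}

The next result is what overcomes the parity obstruction. It says that the restrictions of $\mu$ to short progressions with different moduli are nearly orthogonal, apart from a very sparse set of residue classes.

\begin{theorem}\label{thm:prog}
Suppose $M\ge0$, $\lambda\ge\kappa n$ and $M+\lambda\le n$. To each rough squarefree $m\in\M_M$ one can attach a set $\mathcal{E}_m$ of at most $|m|q^{-2W}$ residue classes modulo $m$ so that the following holds. Let $m_1,\dots,m_Z\in\M_M$ be distinct, rough and squarefree. Let $a_i\in\M_{M+\lambda}$ be coprime to $m_i$, with residue outside $\mathcal{E}_{m_i}$. Then for all sifting functions $S_i$,
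$$\E_{y\in R_\lambda}\Bigl|\sum_{i=1}^Z S_i(y)\,(\mu\rho)(a_i+m_iy)\Bigr|\ \ll_B\ n^{O(1)}Z^{1/2}+n^{-B}Z$$
for every $B$.
\end{theorem}

As in \cite{SS}, and earlier in \cite{CCG}, we use Pellet's formula to identify $\mu$ with a Dirichlet character on cosets of $p^{th}$ powers. Sawin and Shusterman bound the resulting short character sums by a geometric method which needs $q$ to be large. We use instead only those cosets on which the modulus of the character has no large prime factor. There the differencing method of Heath-Brown \cite{HB} and Graham and Ringrose \cite{GR} applies for all $q$. The main work is to show that such cosets are not too rare (\S\ref{s:wronskian}) and that they cover almost every progression evenly (\S\ref{s:cover}).

Passing from pair correlations to a bilinear estimate is the device of \cite{Katai} and \cite{BSZ}. In \S\ref{s:psi}, the reduction to Kloosterman fractions is the dispersion method, as in \cite{FR}. The estimate for them adapts arguments from \cite{FM} and \cite{FS}, and a related estimate occurs in \cite{SS}.

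\begin{remark}
We do not prove the case $k=1$ of (\ref{eq:problem}), which is the twin prime conjecture. Any one form, such as $X+h$, might be an exception in Theorem \ref{thm:bilinear}. We also do not treat $p=2$ or $p=3$. Pellet's formula needs $p$ odd, and (\ref{eq:minor}) needs $p\ge5$.
\end{remark}

\section{A reformulation in terms of correlations}\label{s:reform}

Let $e(\cdot)$ be the standard character of $\mathbb{F}_q((1/T))$, obtained by applying a fixed non-trivial character of $\mathbb{F}_q$ to the coefficient of $T^{-1}$. By the \emph{top $t$ coefficients} of a monic polynomial we mean the $t$ coefficients following the leading one. Monic polynomials coprime to $g$, classified by their residue modulo $g$ and their top $t$ coefficients, form a finite group under multiplication. Its characters are the Hayes characters \cite{Hayes} of modulus $g$ and length $t$. If $\chi$ is a non-principal one, Weil's Riemann hypothesis gives
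\begin{equation}\label{eq:weil}
\sum_{\deg\varpi=j}\chi(\varpi)\ll(\deg g+t+1)\,q^{j/2};
\end{equation}
see \cite{Rhin}. We will also use the bound $\tau(f)\le q^{o(n)}$ for non-zero $f$ of degree $O(n)$.

\begin{lemma}\label{lem:sieve}
Let $S$ be a sifting function. There is a linear combination $S^*=\sum\gamma_{\mathcal P}1_{\mathcal P}$ of indicator functions of residue classes $\mathcal P$, with moduli $g_{\mathcal P}|\Pi$ of degree $o(n)$, such that $\sum|\gamma_{\mathcal P}|/|g_{\mathcal P}|\le n^{O(1)}$ and the following hold on each coset of $R_j$ with $j\gg n$. The mean square of $S-S^*$ is negligible, and the mean of $S$ differs negligibly from its density.
\end{lemma}

\begin{proof}
This is Brun's pure sieve. Let $Y(c)$ be the number of primes at which $c$ is removed. Put $H=\lfloor(\log n)^2\rfloor$ and $S^*=\sum_{i\le H}(-1)^i\binom Yi$. Then $|S-S^*|\le\binom Y{H+1}$, and $2(H+1)w=o(n)$. By the Chinese remainder theorem, the mean of $\binom Y{H+1}^2$ is at most $2^{-H}\prod_{\varpi|\Pi}(1+6k_\varpi/|\varpi|)$. This product is $n^{O(1)}$. It bounds $\sum|\gamma_{\mathcal P}|/|g_{\mathcal P}|$, and $2^{-H}$ times it bounds the difference between the mean of $S^*$ and the density.
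\end{proof}

If $L_1,\dots,L_j$ are distinct forms, then $XL_1\cdots L_j$ has $j+1$ roots modulo each prime not dividing a certain non-zero polynomial $D$ of degree $O(n)$. Since $\prod_{\varpi|D}(1+1/|\varpi|)\ll\log n$, we see that
\begin{equation}\label{eq:density}
\rho(c)\rho(L_1(c))\cdots\rho(L_j(c))\ \text{ is a sifting function of density at most }n^{-j-1+o(1)}.
\end{equation}

We now split the identity $\Lambda(f)=\sum_{ab=f}\mu(a)\deg b$ for $f\in\M_n$. Divisors are always taken to be monic. Partition the integers in $[1,(\frac12-\kappa)n]$ into $O((\log n)^6)$ intervals $I$ of length at most $W$, and define
$$\phi_I(f)=\rho(f)\sum_{ab=f,\ \deg b\in I}\mu(a)\deg b .$$
Put $\alpha_a=(\mu\rho)(a)(n-\deg a)$ if $\deg a<(\frac12+\kappa)n$, and $\alpha_a=0$ otherwise. Let
$$\Theta=\sum_a\frac{\alpha_a}{|a|},\qquad \Psi(f)=\sum_a\alpha_a\Bigl(1_{a|f}-\frac1{|a|}\Bigr).$$
On $\M_n$ we then have
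\begin{equation}\label{eq:decomp}
\rho\Lambda=\Theta\rho+\rho\Psi+\sum_I\phi_I .
\end{equation}

\begin{lemma}\label{lem:theta}
The difference $\Theta\rho-\Lambda^\sharp$ is uniformly negligible.
\end{lemma}

\begin{proof}
Let
$$V(u)=\sum_a\frac{(\mu\rho)(a)}{|a|}u^{\deg a}=(1-u)\prod_{\varpi|\Pi}\Bigl(1-\frac{u^{\deg\varpi}}{|\varpi|}\Bigr)^{-1}.$$
On $|u|\le\exp(1/w)$ we have $|V|\le n^{O(1)}$, so the coefficient of $u^j$ has size at most $n^{O(1)}\exp(-j/w)$. Hence $\Theta$ differs negligibly from $nV(1)-V'(1)=\prod_{\varpi|\Pi}(1-1/|\varpi|)^{-1}$.
\end{proof}

Theorem \ref{thm:bilinear} will follow from the next lemma, which is proved in \S\ref{s:phi} and \S\ref{s:psi}.

\begin{lemma}\label{lem:corr}
Let $S$ be as in Theorem \ref{thm:bilinear}. Let $F_1=d_1X+h_1$ and $F_2=d_2X+h_2$ be distinct forms which are not among $L_1,\dots,L_k$. If $\phi$ is $\rho\Psi$ or one of the $\phi_I$, then
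\begin{equation}\label{eq:corr}
\Bigl|\E_{c\in\M_s}S(c)\phi(F_1(c))\phi(F_2(c))\Bigr|\le n^{-k-2+o(1)}.
\end{equation}
\end{lemma}

\section{Wronskians without large prime factors}\label{s:wronskian}

In \S\S\ref{s:wronskian}--\ref{s:prog}, the integers $M$ and $\lambda$ are as in Theorem \ref{thm:prog}, and $m\in\M_M$ is rough and squarefree. Put $\sigma=\kappa/(10p)$ and $v_1=\lfloor n/(\log n)^5\rfloor$. Choose $v_2=2\sigma n+O(1)$ so that, with $v=v_1+v_2$,
$$\lambda+v=pJ+1\quad\text{for an even integer }J.$$
Thus $J\asymp n$. For $z\in\M_{M+pJ+1}$, the Wronskian
$$N_m(z)=z'm-zm'=m^2(z/m)'$$
is monic of degree $2M+pJ$. It is coprime to $m$ exactly when $z$ is.

Call $z$ \emph{good} if $(z,m)=1$ and $N_m(z)$ is the product of a polynomial of degree at most $n^{2/3}$ and of distinct primes with degrees in $[\sigma n/2,\sigma n]$. Let $G_m$ be the indicator function of the good $z$, and let $\overline G_m$ be its mean over the $z$ coprime to $m$. Clearly
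\begin{equation}\label{eq:invariance}
G_m(z+mx^p)=G_m(z)\quad\text{for }x\in R_{J+1}.
\end{equation}

\begin{lemma}\label{lem:good}
We have $\overline G_m\ge n^{-O(1)}$.
\end{lemma}

We will use the circle method on $\mathbb{T}=\{\theta\in\mathbb{F}_q((1/T)):|\theta|<1\}$. Each $\theta\in\mathbb{T}$ has a reduced approximation $b/r$ with $r$ monic, $\deg r\le J/2$ and $|r\theta-b|<q^{-J/2}$. Define
$$\mathrm{ht}(\theta)=\max(\deg r,\ J+\log_q|r\theta-b|)\in[0,J/2].$$
The set on which $\mathrm{ht}(\theta)\le t$ has measure $O(q^{2t-J})$.

\begin{lemma}\label{lem:rank}
If $X,Y\ge0$ and $X+Y=J+O(1)$, then the left kernel of the pairing $e(\theta xy)$ on $R_X\times R_Y$ has index $\gg q^{\min(X,Y,\mathrm{ht}(\theta))}$ in $R_X$.
\end{lemma}

\begin{proof}
The kernel is in bijection with the set of $(x,x_1)\in R^2$ for which the norm $\max(q^{-X}|x|,q^Y|\theta x-x_1|)$ is less than $1$. The two successive minima of this norm have product $\asymp q^{Y-X}$. The primitive vector $(r,b)$ has norm $\asymp q^{\mathrm{ht}(\theta)-X}\ll q^{(Y-X)/2}$. So the minima are $\asymp q^{\mathrm{ht}(\theta)-X}$ and $\asymp q^{Y-\mathrm{ht}(\theta)}$. The kernel therefore has size $\ll\max(1,q^{X-\mathrm{ht}(\theta)})\max(1,q^{\mathrm{ht}(\theta)-Y})$.
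\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:good}]
Write $f\in K$ as $\sum_{i<p}f_i^pT^i$, and let $\C(f)=f_{p-1}$. This is the Cartier operator. It satisfies $\C(x^pf)=x\,\C(f)$ and $\deg\C(f)\le(\deg f-p+1)/p$, and it kills derivatives. For $u$ coprime to $m$ put $\xi(u)=u'/u\in R/m$, and let $\xi_0=m''/m'\in R/m$. For $N\in R$, the residues of $N\,dT/m^2$ at the roots of $m$ all vanish if and only if $N'\equiv\xi_0N$ modulo $m$. In that case choose $z_0\in R_M$ with $-z_0m'\equiv N$ modulo $m$. Then $N/m^2-(z_0/m)'$ has no finite poles, so it is a polynomial, and $\C(N/m^2)\in R$. A polynomial killed by $\C$ is a derivative. Hence every $N\in\M_{2M+pJ}$ coprime to $m$ with
\begin{equation}\label{eq:exact}
\xi(N)=\xi_0\quad\text{and}\quad\C(N/m^2)=0
\end{equation}
equals $N_m(z)$ for $q^{J+1}$ values of $z$.

Put $n_0=M+pJ/2$ and $j=\lfloor n^{2/3}\rfloor$. Choose two disjoint sets of integers in $[\sigma n/2,\sigma n]$, with sums $n_0-j$ and $n_0$. Let $\mathcal{A}_1$ consist of the products of an element $u_0\in\M_j$ and of one prime not dividing $m$ of each degree in the first set. Define $\mathcal{A}_2$ in the same way from the second set, without the factor $u_0$. Then $\mathcal{A}_i\subset\M_{n_0}$ and $\#\mathcal{A}_i\ge q^{n_0}n^{-O(1)}$. The products $u_1u_2$ with $u_i\in\mathcal{A}_i$ are distinct. They are coprime to $m$, because $m$ is rough and $j\le w$. It will suffice to show that at least $q^{M+pJ-J}n^{-O(1)}$ of them satisfy (\ref{eq:exact}). Their number is $\sum_{\xi\in R/m}\int_{\mathbb T}U_\xi(\theta)\,d\theta$, where
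$$U_\xi(\theta)=\sum_{\substack{u_i\in\mathcal{A}_i\\ \xi(u_1)=\xi,\ \xi(u_2)=\xi_0-\xi}}e\bigl(\theta\,\C(u_1u_2/m^2)\bigr).$$
Each of these integrals is non-negative.

Let $\Gamma_\xi=\{u\in R:u'\equiv\xi u\bmod m\}$. Call $\xi$ \emph{balanced} if $\Gamma_\xi$ has no non-zero element of degree less than $M-J/20$. An element $u$ with $(u,m)=g$ lies in at most $|g|$ of the $\Gamma_\xi$. Summing over $g$ and $u$, we find that at most $q^{M-J/20+o(n)}$ values of $\xi$ are unbalanced. We keep only the balanced ones.

\smallskip
\noindent\emph{Minor arcs.} Let $x\in R$ act on $R$ as multiplication by $x^p$. Then $R$ is free of rank $p$, and $\C(u_1u_2)$ is a perfect pairing on it. Each $\Gamma_\xi$ is a submodule of index $|m|$, since $u\mapsto u'-\xi u$ maps $mR$ onto $R/m$. The pairing $\langle u_1,u_2\rangle=\C(u_1u_2/m^2)$ takes values in $R$ on $\Gamma_\xi\times\Gamma_{\xi_0-\xi}$. Its determinant there has absolute value $|m|\cdot|m|\cdot|m|^{-2}=1$, so it is perfect.

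For $0\le i<p$, let $g_i\in\Gamma_\xi$ have least degree subject to $\deg g_i\equiv i$ modulo $p$. The $g_i$ form a basis of $\Gamma_\xi$, and counting the degrees which do not occur gives $\sum(\deg g_i-i)=pM$. If $\xi$ is balanced, it follows that $|\deg g_i-M|\le pJ/20+O(1)$. Write $u_1=\sum x_i^pg_i$ and $y_i=\langle g_i,u_2\rangle$, so that $\langle u_1,u_2\rangle=\sum x_iy_i$. When $u_1,u_2\in\M_{n_0}$ we have $x_i\in R_{X_i}$ and $y_i\in R_{Y_i}$, with
$$X_i=\frac{n_0-\deg g_i}p+O(1),\qquad Y_i=\frac{n_0+\deg g_i-2M}p+O(1).$$
Here $X_i+Y_i=J+O(1)$, and $X_i,Y_i\ge0.45J-O(1)\ge0.9\,\mathrm{ht}(\theta)-O(1)$. The Cauchy--Schwarz inequality and Lemma \ref{lem:rank} now give
\begin{equation}\label{eq:minor}
U_\xi(\theta)\ll q^{pJ}q^{-0.45\,p\,\mathrm{ht}(\theta)}\le q^{pJ}q^{-2.25\,\mathrm{ht}(\theta)}.
\end{equation}
So the $\theta$ with $\mathrm{ht}(\theta)>\sqrt n$ contribute $O(q^{M+pJ-J-\sqrt n/4})$ in total.

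\smallskip
\noindent\emph{Major arcs.} Suppose $\theta=b/r+\eta$ has height at most $\sqrt n$. Then $(r,m)=1$. If $\xi(N)=\xi_0$, then $e(\theta\,\C(N/m^2))$ is the value at $N$ of the additive character
$$\Phi(N)=e\bigl(b\,\overline m\,\C(Nm^{p-2})/r\bigr)\ e\bigl(\eta\,\C(N/m^2)\bigr),$$
where $\overline m$ is inverse to $m$ modulo $r$. On $\M_{2M+pJ}$, the first factor depends only on $N$ modulo $r^p$, and the second only on the top $O(\sqrt n)$ coefficients. The first factor is non-constant if $r\ne1$. The second is non-constant if $|\eta|\ge q^{-J}$, as one sees by adding $m^2T^{p-1}x^p$ to $N$ with $x\in R_J$. Write $u_1u_2=u_0u$. For fixed $u$, as $u_0$ runs over $\M_j$, the residue and the top coefficients in question are jointly equidistributed. Hence $\sum_{u_1,u_2}\Phi(u_1u_2)=0$ unless $|\theta|<q^{-J}$. If $|\theta|<q^{-J}$, then $\Phi=1$ on $\M_{2M+pJ}$.

We detect the condition $\xi(N)=\xi_0$ by additive characters $\psi$ of $R/m$. For $\psi\ne1$, the function $\psi\circ\xi$ is a non-principal Dirichlet character modulo $m^2$. Fix $u_0$, expand $u\mapsto\Phi(u_0u)$ in $q^{o(n)}$ Hayes characters of modulus $r^p$, and apply (\ref{eq:weil}) to each prime factor of $u$. This gives
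$$\sum_{\xi\in R/m}U_\xi(\theta)=1_{|\theta|<q^{-J}}\,\frac{\#\mathcal{A}_1\,\#\mathcal{A}_2}{|m|}+O(q^{n_0+o(n)}).$$
It remains to remove the unbalanced $\xi$. Let $A_i(\xi)$ be the number of $u\in\mathcal{A}_i$ with $\xi(u)=\xi$. Parseval's identity and (\ref{eq:weil}) give $\sum_\xi(A_i(\xi)-\#\mathcal{A}_i/|m|)^2\le q^{n_0+o(n)}$. Hence the sum of $A_1(\xi)A_2(\xi_0-\xi)$ over the unbalanced $\xi$ is at most $q^{M+pJ-J/20+o(n)}$.

The major arcs have measure $q^{-J+o(n)}$. The balanced $\xi$ therefore contribute
$$(1+o(1))\,q^{-J}\,\#\mathcal{A}_1\,\#\mathcal{A}_2/|m|\ \ge\ q^{M+pJ-J}n^{-O(1)}$$
in all, as required.
\end{proof}

\section{Cosets of $p^{th}$ powers and Hayes characters}\label{s:cover}

Let $\ell=\ell_1\ell_2$, where $\ell_i$ runs over the primes of degree $v_i$. Define
$$V_\ell=\{\ell^{p-1}x^p:x\in R_{J-v+1}\}.$$
This is a subgroup of $R_\lambda$. By (\ref{eq:invariance}), the function $a\mapsto G_m(\ell a)$ on $\M_{M+\lambda}$ is invariant under translation by $mV_\ell$.

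\begin{lemma}\label{lem:cover}
For large $n$,
$$\E_{a\in\M_{M+\lambda}}\rho(a)1_{(a,m)=1}\Bigl|\E_\ell G_m(\ell a)-\overline G_m\Bigr|\le q^{-3W}.$$
\end{lemma}

\begin{proof}
We will use the following observation three times. If a function on $\M_j$ is invariant under a subgroup of $R_j$ which maps onto $R/g$, then its mean over the multiples of $g$ equals its mean over $\M_j$. Note that $x\mapsto x^p$ is a bijection of $R/g$ when $g$ is squarefree.

We have $\ell_1\nmid m$ because $v_1\le w$. We may discard the $\ell_2$ dividing $m$, which form a proportion $O(nq^{-v_2})$. By the observation, $G_m(\ell_1f)$ has mean $\overline G_m$ over the $f\in\M_{M+\lambda+v_2}$ coprime to $m$. So its mean $\gamma(\ell_1)$ over the $f$ coprime to $m\ell_1$ is $\overline G_m+O(q^{-v_1})$. Put
$$H_{\ell_1}(f)=\bigl(G_m(\ell_1f)-\gamma(\ell_1)\bigr)1_{(f,m\ell_1)=1}.$$
This has mean zero, and it is invariant under $f\mapsto f+m\ell_1^{p-1}x^p$ for $x\in R_{J-v_1+1}$. It will suffice to show that
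\begin{equation}\label{eq:dual}
\E_\ell\E_a\epsilon(a)H_{\ell_1}(\ell_2a)\ll n\,q^{-v_1/(2p)}
\end{equation}
for every function $\epsilon$ with $|\epsilon|\le1$ which is supported on rough $a$ coprime to $m$.

Put $t=3p^2v_1$, so that $t\le w$. For monic $r$ of degree at most $t$, let $\mathfrak{M}_r$ be the group of characters of $R_{M+\lambda}$ which are trivial on $mrR\cap R_{M+\lambda-t}$. Let $\mathfrak{M}$ be the union of these groups. Since $\mathfrak{M}_{r_1}\cap\mathfrak{M}_{r_2}=\mathfrak{M}_{(r_1,r_2)}$, we have $1_{\mathfrak M}=\sum_rc_r1_{\mathfrak{M}_r}$ with $c_r=\sum_{\deg g\le t-\deg r}\mu(g)\in\{1,1-q\}$. Accordingly
$$\epsilon=\epsilon^\flat+\sum_rc_r\epsilon_r .$$
Here $\epsilon^\flat$ is the part of the Fourier expansion of $\epsilon$ outside $\mathfrak{M}$, and $\epsilon_r$ is obtained by averaging $\epsilon$ over polynomials with the same residue modulo $mr$ and the same top $t$ coefficients.

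Let $\zeta\notin\mathfrak{M}$ be a character. We claim that $\zeta$ is trivial on $mV_\ell$ for only a proportion $O(nq^{-v_1/p})$ of the $\ell$. Call $\ell_2$ \emph{rich} if the elements $\ell_1^{p-1}$, for those $\ell_1$ with $\zeta(mV_{\ell_1\ell_2})=1$, span $K$ over $K^p$. Suppose $\ell_2$ is rich, and apply Cramer's rule in the basis $1,\dots,T^{p-1}$. We obtain a non-zero $r$ of degree at most $p^2v_1$ such that each $rT^i$ is a combination of these elements, with coefficients in $\mathbb{F}_q[T^p]$ of degree at most $p^2v_1$. Thus $\zeta$ is trivial on $mr\ell_2^{p-1}R_j$, where $j=\lambda-(p-1)v-p^2v_1$.

Suppose $\tilde\ell_2$ is a second rich prime, with associated polynomial $\tilde r$. Since $j-p^2v_1\ge(p-1)v_2$, we have
$$\ell_2^{p-1}R_{j-p^2v_1}+\tilde\ell_2^{\,p-1}R_{j-p^2v_1}=R_{\lambda-(2p^2+p-1)v_1}.$$
So $\zeta$ is trivial on $mr\tilde rR_{\lambda-t}$, contrary to $\zeta\notin\mathfrak{M}$. Hence at most one $\ell_2$ is rich.

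For any other $\ell_2$, the relevant $\ell_1^{p-1}$ lie in a $K^p$-hyperplane of $K$. This is a polynomial equation of degree $p-1$ in the $p$ coordinates of $\ell_1$. It is not an identity, because $x^{p-1}=x^p\cdot x^{-1}$ shows that the $(p-1)^{st}$ powers span $K$. Each coordinate of an element of $\M_{v_1}$ ranges over $\gg q^{v_1/p}$ values. So the equation holds for a proportion $O(q^{-v_1/p})$ of $\M_{v_1}$, and the claim follows.

The function $a\mapsto H_{\ell_1}(\ell_2a)$ is invariant under $mV_\ell$. So the Cauchy--Schwarz inequality and the claim bound the contribution of $\epsilon^\flat$ to (\ref{eq:dual}) by
$$\Bigl(\E_\ell\sum_{\zeta\notin\mathfrak{M},\ \zeta(mV_\ell)=1}|\hat\epsilon(\zeta)|^2\Bigr)^{1/2}\ll(nq^{-v_1/p})^{1/2}.$$

Now fix $r$ and $\ell_1$. Since $\deg r\le w$, the function $\epsilon_r$ is supported on polynomials coprime to $mr$. So $\epsilon_r=\sum_\chi b_\chi\chi$ with $\sum|b_\chi|^2\le1$, where $\chi$ runs over the Hayes characters of modulus $mr$ and length $t$. Put $\hat H(\chi)=\E_f\chi(f)H_{\ell_1}(f)$, so that $\sum|\hat H(\chi)|^2\le1$. The function $\chi H_{\ell_1}$ is invariant under the group $\{m\ell_1^{p-1}(rx)^p:x\in R_{v_2}\}$, whose elements are too small to affect the top $t$ coefficients. This group maps onto $R/\ell_2$. Hence
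$$\E_{\ell_2}\E_a\epsilon_r(a)H_{\ell_1}(\ell_2a)=\sum_\chi b_\chi\hat H(\chi)\E_{\ell_2}\overline{\chi(\ell_2)}.$$
The observation also shows that $H_{\ell_1}$ has mean zero on the multiples of each squarefree $g|r$ coprime to $\ell_1$. So $\hat H$ vanishes at the principal character, and by (\ref{eq:weil}) the sum above is $O(n^2q^{-v_2/2})$. There are $q^{o(n)}$ choices of $r$, so (\ref{eq:dual}) follows.
\end{proof}

\section{Proof of Theorem \ref{thm:prog}}\label{s:prog}

We need the following version of the estimate in \cite{GR}.

\begin{lemma}\label{lem:vdc}
Let $\varpi$ have degree at most $\sigma n$, and let $\chi$ be the quadratic character modulo $\varpi$. For $1\le i\le u=O(1)$, let $f_i$ be a function on $R$ with $|f_i|\le1$, periodic modulo a polynomial $g_i$ which is coprime to $\varpi$ and has degree at most $\sigma n$. If $j\ge2\sigma n$, then for all $x_0$,
$$\Bigl|\E_{x\in R_j}\chi(x+x_0)\prod_if_i(x)\Bigr|^{2^u}\ll|\varpi|^{-1/2}.$$
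\end{lemma}

\begin{proof}
The function $f_i$ is invariant under the subgroup $g_iR_{\deg\varpi}$ of $R_j$, and this subgroup maps bijectively to $R/\varpi$. Applying the Cauchy--Schwarz inequality once for each $i$ bounds the left side by
$$\E_{x,x_1,\dots,x_u\in R/\varpi}\ \prod_{E\subset\{1,\dots,u\}}\chi\Bigl(x+\sum_{i\in E}x_i\Bigr).$$
The $2^u$ shifts are distinct for all but a proportion $O(1/|\varpi|)$ of the tuples $(x_i)$. When they are distinct, Weil's bound applies to the sum over $x$.
\end{proof}

Let $\mathcal{E}_m$ be the set of classes coprime to $m$ on which $\rho(a)|\E_\ell G_m(\ell a)-\overline G_m|$ has mean greater than $q^{-W}$. By Lemma \ref{lem:cover}, $\#\mathcal{E}_m\le|m|q^{-2W}$. In the notation of the theorem, put
$$Q_i(y)=S_i(y)(\mu\rho)(a_i+m_iy),\qquad z_i=\ell(a_i+m_iy),\qquad N_i=N_{m_i}(z_i).$$
By Lemma \ref{lem:good} and the choice of $\mathcal{E}_{m_i}$, the difference between $Q_i$ and $Q_i\E_\ell G_{m_i}(z_i)/\overline G_{m_i}$ has negligible mean absolute value. We make this replacement and apply the Cauchy--Schwarz inequality in $(\ell,y)$. The diagonal terms give $n^{O(1)}Z^{1/2}$. It remains to show that each off-diagonal term, say
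\begin{equation}\label{eq:offdiag}
\E_\ell\E_{y\in R_\lambda}G_{m_1}(z_1)G_{m_2}(z_2)Q_1(y)Q_2(y),
\end{equation}
is negligible.

For each $\ell$, split $R_\lambda$ into cosets of $V_\ell$. On a coset, $N_1$ and $N_2$ are constant, and so is each $a_i+m_iy$ modulo $\ell$. We may restrict to cosets on which $z_1$ and $z_2$ are good. We may also assume that $m_i$ and $a_i+m_iy$ are coprime to $\ell$, since this fails with probability $O(q^{-v_1})$. Then $\mu(a_i+m_iy)=\mu(z_i)$.

We next show that it is rare for $N_1$ and $N_2$ to share a prime $\varpi\nmid m_1$ of degree in $[\sigma n/2,\sigma n]$. Such a prime divides
$$m_2^2N_1-m_1^2N_2=(m_1m_2)^2\bigl(\ell\,(a_1/m_1-a_2/m_2)\bigr)',$$
which is independent of $y$. Now $a_1/m_1\ne a_2/m_2$, and the ratio of two values of $\ell$ is not a $p^{th}$ power. So this polynomial vanishes for at most one $\ell$. For every other $\ell$ there are $O(1)$ possible primes $\varpi$, and they do not divide $\ell$. Adding $T\ell^{p-1}x^p$ to $y$, with $x\in R_{\deg\varpi}$, adds $m_1^2(\ell x)^p$ to $N_1$. Thus each possible $\varpi$ divides $N_1$ with probability $1/|\varpi|$, which is negligible.

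On each remaining coset $\{y_0+\ell^{p-1}x^p\}$, choose a prime $\varpi$ of degree in $[\sigma n/2,\sigma n]$ which divides $N_1$ exactly once and does not divide $N_2$. For monic $z$, Pellet's formula says that $\mu(z)$ is $(-1)^{\deg z}$ times the quadratic character of the discriminant of $z$. Equivalently, $\mu(z)$ is the Jacobi symbol $(z'/z)$ up to a sign depending only on $\deg z$. Since $z_i'm_i\equiv N_i$ modulo $z_i$, quadratic reciprocity gives
$$\mu(z_i)=\pm\Bigl(\frac{z_i}{m_i}\Bigr)\Bigl(\frac{z_i}{N_i}\Bigr).$$
The sign and the first symbol are constant on the coset. As a function of $x$, the polynomial $z_i$ is a constant plus $m_i(\ell x)^p$. Hence $(z_1/\varpi)=\pm\chi(x+x_0)$ for some $x_0$, with $\chi$ as in Lemma \ref{lem:vdc}. The rest of $\mu(z_1)\mu(z_2)$ is a product of $O(1)$ functions of the kind allowed in that lemma.

The other factors of $Q_1Q_2$ multiply to a sifting function of $x$, or to zero. We replace this function by the approximation in Lemma \ref{lem:sieve}, whose coefficients have total size $q^{o(n)}$. Since $J-v\ge2\sigma n$, Lemma \ref{lem:vdc} applies to each term, with $1_{\mathcal P}$ as one more $f_i$, and it saves a fixed power of $q^n$. So (\ref{eq:offdiag}) is negligible, which proves the theorem.

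\section{Analysis of $\phi_I$}\label{s:phi}

We prove Lemma \ref{lem:corr} for $\phi=\phi_I$. Put
$$\Delta=d_2F_1-d_1F_2=d_2h_1-d_1h_2\ne0 .$$
Expand (\ref{eq:corr}) as a sum over $c$ and over factorizations $F_i(c)=a_ib_i$ into rough polynomials with $\deg b_i\in I$.

A rough polynomial of degree $n$ has at most $2^{n/w}$ divisors. The proportion of $c$ for which some $\varpi\nmid\Pi$ satisfies $\varpi^2|F_i(c)$ or $\varpi|(\Delta,F_i(c))$ is $O(nq^{-w})$. Since $4^{n/w}q^{-w}$ is negligible, we may restrict to pairs for which $b_1b_2$ is squarefree and coprime to $\Delta$. Let $j_i=\deg b_i$. For each such pair, $c$ runs over a coset of $b_1b_2R_{\lambda_0}$, where $\lambda_0=s-j_1-j_2\ge\kappa n$.

Suppose first that $|j_1-j_2|\le(\log n)^2$. The sum of $1/|b|$ over rough $b$ of degree at most $n$ is $O(n/w)$. Using $\deg b=\sum_{g|b}\Lambda(g)$, we deduce that the same sum over rough $b\in\M_j$ is at most $n^{-1+o(1)}$ for each $1\le j\le n$. By Lemma \ref{lem:sieve} and (\ref{eq:density}), the mean of $S(c)\rho(F_1(c))\rho(F_2(c))$ on each coset is at most $n^{-k-3+o(1)}$. The weight $j_1j_2$ is at most $n^2$. So each pair $(j_1,j_2)$ contributes at most $n^{-k-3+o(1)}$. There are $n^{1+o(1)}$ such pairs, which is acceptable.

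We now show that each other pair $(j_1,j_2)$ contributes negligibly. By symmetry we may suppose $j_2>j_1+(\log n)^2$. We will use Theorem \ref{thm:prog} with $M=j_2$, $\lambda=n-j_1-j_2$ and moduli $b_2$. We have
$$d_2b_1a_1\equiv\Delta\pmod{b_2}.$$
So $a_1$ is coprime to $b_2$. Moreover, for fixed $b_2$, different $b_1$ give different residues of $a_1$. Thus the pairs $(b_1,b_2)$ for which this residue lies in $\mathcal{E}_{b_2}$ number at most $q^{2j_2-2W}\le q^{j_1+j_2-W}$, and we discard them.

Fix $b_1$. For each $b_2$, the polynomial $a_2$ runs over one of the $q^{j_1+n-s}$ cosets of $d_2b_1R_{\lambda_0}$ in $\M_{n-j_2}$. Group the $b_2$ according to this coset, and choose one base point $a_2^0$ in each coset. Within a group we have
$$a_2=a_2^0+d_2b_1x,\qquad c=c^0+b_1b_2x,\qquad a_1=a_1^0+b_2d_1x\qquad(x\in R_{\lambda_0}),$$
where $c^0$ and $a_1^0$ depend on $b_2$. The factor $(\mu\rho)(a_2)$ does not depend on $b_2$. We remove it by summing over $b_2$ first and taking absolute values.

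Now fix $x$ modulo $d_1$, and put $y=d_1x\in R_\lambda$. For each $b_2$, the function $S(c)$ is then either zero or the restriction of a sifting function of $y$. We separate the $b_2$ according to whether it is zero, extend the outer sum to all $y\in R_\lambda$, and apply Theorem \ref{thm:prog}. Since $|d_1|\le q^{n-s}\le n^{O(1)}$, a group with $Z$ members contributes
$$\ll_B\ q^{-j_1-j_2}\bigl(n^{O(1)}Z^{1/2}+n^{-B}Z\bigr)$$
to (\ref{eq:corr}). For fixed $b_1$ we have $\sum Z\le q^{j_2}$ and $\sum Z^{1/2}\le q^{(j_1+n-s+j_2)/2}$. Summing over $b_1$ gives $O_B(n^{O(1)}q^{(j_1-j_2)/2}+n^{-B})$, which is negligible.

\section{Analysis of $\Psi$}\label{s:psi}

A bar now denotes an inverse modulo the denominator of the fraction in which it occurs.

\begin{lemma}\label{lem:kloos}
Let $l_1,l_2\in[0.499n,0.501n]$, and let $\chi$ be a Hayes character of modulus $g$ and length $t$ with $\deg g+t\le0.001n$. Then for large $n$,
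$$\E_{m\in\M_{l_2}}\mu^2(m)\max_{(b,m)=1}\Bigl|\E_{a\in\M_{l_1}}1_{(a,m)=1}(\mu\rho\chi)(a)\,e(b\overline a/m)\Bigr|\le q^{-n/100}.$$
\end{lemma}

\begin{proof}
Write $\mu=\mu_1+\mu_2$, where $\mu_1$ is the part in degrees at most $0.05n$. We multiply Vaughan's identity $\mu=2\mu_1-\mu_1*\mu_1*1+\mu_2*\mu_2*1$ by $\rho$. The first term vanishes on $\M_{l_1}$. The third is a convolution over $a=u_1u_2$ in which both factors have degree at least $0.05n$. We call such a convolution bilinear.

In the second term, expand the last factor as $\rho(u)=\sum_{f|(u,\Pi)}\mu(f)$. If $\deg f>0.05n$, list the primes of $f$ according to a fixed ordering, and write $f=f_1f_2$ with $f_1$ the shortest initial product of degree greater than $0.05n$. Then $\deg f_1\le0.05n+w$. The condition that the last prime of $f_1$ precedes the first prime of $f_2$ is an inequality between two integers in $[1,q^n]$. Fourier expansion separates it at the cost of a factor $O(n)$. So these terms are also bilinear, with $u_1=f_1$. All coefficients have size at most $q^{o(n)}$.

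In the terms with $\deg f\le0.05n$ there remains an inner sum of $\chi(u)e(b\overline u/m)$ over $u\in\M_j$, with $j\ge0.349n$ and a new value of $b$. Expand $\chi$ in at most $q^{0.001n}$ additive characters. Split $\M_j$ into at most $q^{0.002n}$ cosets of $R_{\min(j,l_2)}$, and complete each sum modulo $m$. Weil's bound $\tau(m)|m|^{1/2}$ for Kloosterman sums shows that the inner sum is $O(q^{0.26n})$, which is sufficient.

Consider a bilinear term with $\deg u_i=j_i$, where we may suppose $0.05n\le j_1\le j_2$. Let $\Sigma_m$ be its size, divided by $q^{l_1}$ and maximized over $b$. Let $q^{4j}E_m(j)$ be the number of solutions of $\overline x_1+\overline x_2\equiv\overline x_3+\overline x_4$ modulo $m$ with $x_i\in\M_j$ coprime to $m$. Two applications of the Cauchy--Schwarz inequality remove the coefficients, and Parseval's identity on $R/m$ then gives
$$\Sigma_m^4\le q^{o(n)}\bigl(|m|E_m(j_1)E_m(j_2)\bigr)^{1/2}.$$
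If $1/x_1+1/x_2-1/x_3-1/x_4\ne0$, then $m$ divides its numerator, which leaves $q^{o(n)}$ choices of $m$. If it is zero, write $1/x_1+1/x_2=r_1/r_2$. Then $(r_1x_3-r_2)(r_1x_4-r_2)=r_2^2$, which leaves $q^{o(n)}$ choices of $(x_3,x_4)$. Hence $\E_mE_m(j)\le q^{o(n)}(q^{-l_2}+q^{-2j})$. It follows that
$$\E_m\Sigma_m^4\le q^{(0.501-0.1-0.499)n/2+o(n)},$$
and so $\E_m\Sigma_m\le q^{-0.012n}$.
\end{proof}

We now show that (\ref{eq:corr}) is negligible when $\phi=\rho\Psi$. We have $\Psi\ll n\tau$ and $q^{n-s}\le n^{O(1)}$, so $\Psi(F_i(c))$ has fourth moment $n^{O(1)}$. Apply Lemma \ref{lem:sieve} to $S(c)\rho(F_1(c))\rho(F_2(c))$. It will then suffice to show that $\Psi(F_1(c))\Psi(F_2(c))$ has negligible mean on each class $c\equiv c_0$ modulo $g$, where $g|\Pi$ and $\deg g=o(n)$.

On such a class, $1_{a|F_i(c)}$ has mean exactly $1/|a|$ whenever $\alpha_a\neq0$. So the mean in question is
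\begin{equation}\label{eq:dispersion}
\sum_{a_1,a_2}\alpha_{a_1}\alpha_{a_2}\Bigl(D(a_1,a_2)-\frac1{|a_1a_2|}\Bigr),
\end{equation}
where $D(a_1,a_2)$ is the proportion of the class on which $a_1|F_1(c)$ and $a_2|F_2(c)$.

Consider the pairs with $(a_2,a_1\Delta)\ne1$. Each $c$ counted by $D$ then has $\varpi|(\Delta,F_2(c))$ for some $\varpi$ with $w<\deg\varpi<(\frac12+\kappa)n$. So the terms $D$ contribute at most $n^{O(1)}4^{n/w}q^{-w}$. The terms $1/|a_1a_2|$ contribute at most $n^{O(1)}q^{-w}$. Both are negligible.

For the other pairs, $c$ lies in a single class $c^*$ modulo $Q=ga_1a_2$. By orthogonality of characters,
$$D(a_1,a_2)-\frac1{|a_1a_2|}=\frac1{|a_1a_2|}\sum_{\substack{r\ne0\\ \deg r<\deg Q-s}}e\Bigl(\frac{r(c^*-T^s)}Q\Bigr).$$
This sum is empty unless both $a_i$ have degree at least $(\frac12-\kappa-o(1))n$, and in it $\deg r\le2\kappa n+o(n)$. Write $F_1(c^*)=a_1b_1$. Then $d_2a_1b_1\equiv\Delta$ modulo $a_2$, and $a_1b_1\equiv F_1(c_0)$ modulo $d_1g$. Hence, modulo $R$,
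$$\frac{c^*-T^s}Q=\frac{b_1}{d_1ga_2}-\frac{F_1(T^s)}{d_1Q}\equiv\frac{\Delta\,\overline{d_1d_2ga_1}}{a_2}+\frac{F_1(c_0)\,\overline{a_1a_2}}{d_1g}-\frac{F_1(T^s)}{d_1Q}.$$
Fix $r$, $a_2$ and $\deg a_1$. The last two terms give a factor which depends only on $a_1$ modulo $d_1g$ and on the top $n-s$ coefficients of $a_1$. We expand this factor in $q^{o(n)}$ Hayes characters, with coefficients of size at most $1$.

Put $r_0=(r,a_2)$ and $m=a_2/r_0$. The first term gives $e(b\overline a_1/m)$ with $(b,m)=1$. We absorb the condition $(a_1,r_0)=1$ into the Hayes character. For each choice of $r$, $r_0$, the character and the two degrees, Lemma \ref{lem:kloos} now applies to the sum over $a_1$ and $m$. These pairs therefore contribute at most $q^{2\kappa n-n/100+o(n)}$ to (\ref{eq:dispersion}). This completes the proof of Lemma \ref{lem:corr}.

\section{Proof of Theorem \ref{thm:bilinear}}

The functions $\Lambda$ and $\rho\Lambda$ differ at only $O(q^{n/2})$ points of $\M_n$. By (\ref{eq:decomp}) and Lemma \ref{lem:theta}, it will suffice to prove the following for each of the $O((\log n)^6)$ functions $\phi$ in Lemma \ref{lem:corr}. The set $\mathcal{L}$ of forms $L\notin\{L_1,\dots,L_k\}$ with
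$$\Bigl|\E_c\beta(c)\phi(L(c))\Bigr|\ge n^{-2/5}$$
has size $Z\le n^{k+3.8+o(1)}$.

Let $\Omega$ count prime factors with multiplicity. If $f\in\M_n$, the product $g$ of its $\lfloor\Omega(f)/2\rfloor$ smallest prime factors has degree at most $n/2$, and $\tau(f)^2\le4\cdot16^{\Omega(g)}$. Since $\phi\ll n\rho\tau$, this gives
$$\E_c\phi(L(c))^2\ll n^2\sum_{\deg g\le n/2}\frac{\rho(g)16^{\Omega(g)}}{|g|}\ll n^2(n/w)^{16}=n^{2+o(1)}.$$
By Lemma \ref{lem:sieve} and (\ref{eq:density}), $\E_c\beta(c)^2\le n^{k+1+o(1)}$. For suitable signs $\epsilon_L$, the Cauchy--Schwarz inequality and Lemma \ref{lem:corr} now give
$$Z^2n^{-4/5}\le\E_c\beta(c)^2\cdot\E_cS(c)\Bigl(\sum_{L\in\mathcal L}\epsilon_L\phi(L(c))\Bigr)^2\le n^{k+3+o(1)}Z+n^{-1+o(1)}Z^2 .$$
Hence $Z\le n^{k+3.8+o(1)}$, as required.

\section{Proof of Theorems \ref{thm:tuples} and \ref{thm:chen}}\label{s:last}

In Theorem \ref{thm:tuples} we may discard the tuples with a repeated form. We replace $\Lambda(L_i(c))$ by $\Lambda^\sharp(L_i(c))$ for $i=1,\dots,k$ in turn. At the $i^{th}$ step, fix the other $k-1$ forms, and let $\beta$ be the product of $\Lambda(c)$ and the factors attached to them. Both $\Lambda$ and $\Lambda^\sharp$ are at most $n$. So after discarding the negligible contribution of proper prime powers, $\beta$ satisfies the hypothesis of Theorem \ref{thm:bilinear} for these $k-1$ forms. The replacement therefore changes the average by $O(n^{-1/3})$ for all but $n^{k+3}$ choices of $L_i$. These are a proportion at most $1/n$ of $\mathcal{F}_i$.

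By Lemma \ref{lem:sieve} and (\ref{eq:weil}), the average $\E_c\Lambda(c)\prod_i\rho(L_i(c))$ differs negligibly from
$$\prod_{\varpi|\Pi}\Bigl(1-\frac{\omega(\varpi)-1}{|\varpi|-1}\Bigr)=\prod_{\varpi|\Pi}\Bigl(1-\frac{\omega(\varpi)}{|\varpi|}\Bigr)\Bigl(1-\frac1{|\varpi|}\Bigr)^{-1}.$$
Multiplying by $\prod_{\varpi|\Pi}(1-1/|\varpi|)^{-k}$ gives the part of $\mathfrak{S}(L_1,\dots,L_k)$ over $\varpi|\Pi$. The rest of that product is $1+O(nq^{-w})$, since $\omega(\varpi)=k+1$ for all but $O(n)$ primes. This proves Theorem \ref{thm:tuples}.

We turn to Theorem \ref{thm:chen}. Let $d$ run over the products of $k-1$ distinct primes of degree $\lceil6\log_qn\rceil$ which do not divide $h$. For large $n$ there are more than $n^5$ such $d$. Take $s=n-\deg d$, which satisfies Definition \ref{def:form} for some $A$ depending only on $k$. The polynomials $L=dX-h$ are forms, and
$$\mathfrak{S}(L)\ge\prod_\varpi\Bigl(1-\frac1{(|\varpi|-1)^2}\Bigr)>0 .$$
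Theorem \ref{thm:tuples}, applied to this single family, gives a $d$ with $\E_c\Lambda(c)\Lambda(dc-h)\gg1$. Proper prime powers contribute negligibly. So there is a prime $c$ of degree $s$ for which $P=dc-h$ is prime. Then $P+h=dc$ is a product of exactly $k$ distinct primes, which proves (i).

For (ii), let $F\in\M_n$. Choose $d$ as before but coprime to $F$, take $s=n-1-\deg d$, and use the forms $L=F-dX$. The same argument gives primes $c$ and $P$ with $F=P+dc$.

\end{document}
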